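\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{propo}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Computing the topology of intersections of quadrics]{Connected components and Betti numbers of intersections of real quadrics in singly exponential time in the number of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be the subset of $\R^n$ defined by $k$ quadratic inequalities with integer coefficients of bit size at most $\tau$. We prove that all the Betti numbers of $S$ with $\Z_2$ coefficients, and in particular the number of its connected components, can be computed deterministically in time
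$$(n+k)^{O(k)}\tau^{O(1)}.$$
This answers, in the bit model, a question of Basu. The best previous bound, even for counting components, has the shape $n^{2^{O(k)}}$. Under the Exponential Time Hypothesis the exponent $O(k)$ cannot be lowered to $o(k)$. The proof applies to integrals the duality between the variables and the equations of a quadratic system: we read the real topology from the monodromy of a period, and we find the differential equation of this period by integrating out the variables.
\end{abstract}

\maketitle

\section{Introduction}

We study the cost of computing the topology of the set
$$S=\{x\in\R^n\,|\,p_1(x)\geq0,\ldots,p_k(x)\geq 0\},\qquad \deg p_a\leq 2 .$$
We write $b_i$ for Betti numbers with $\Z_2$ coefficients and $b$ for their sum.

For such sets the number of variables and the number of equations exchange their roles. A question about $k$ quadrics in $n$ variables becomes a question about the $k$-dimensional linear system they span, and about its determinantal hypersurface, whose degree is only $O(n)$. This duality goes back to Agrachev \cite{Ag}. Lerario \cite{Le} used it to recover Barvinok's bound $n^{O(k)}$ on the total Betti number \cite{Bar97}, and to prove the sharp bound $O(n)^{k-1}$ for intersections of $k$ projective quadrics.

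Algorithms have lagged behind these bounds. For the Betti numbers of $S$, and even for $b_0(S)$, the best known complexity that is polynomial in $n$ is \cite{BaTop,BaPaRo}
$$\textrm{Basu's bound:}\quad n^{2^{O(k)}}.$$
Among the open problems of the survey \cite{BaSurvey}, Basu asks whether the components of $S$ can be counted with complexity $n^{O(k)}$, or at least $n^{O(k^2)}$. We obtain the first exponent, for all the Betti numbers at once.

\begin{teo}\label{main}
There is a deterministic algorithm which, given $p_1,\ldots,p_k\in\Z[x_1,\ldots,x_n]$ of degree at most two and bit size at most $\tau\geq2$, computes all the numbers $b_i(S)$ in $(n+k)^{O(k)}\tau^{O(1)}$ bit operations.
\end{teo}

The same bound holds with strict inequalities, with unions, and for connectivity queries. Two limitations should be kept in mind. The algorithms of \cite{BaTop,BaPaRo} count arithmetic operations over any real closed field, and the question in \cite{BaSurvey} is phrased in that model; our algorithm works over $\Z$, and its number of steps depends on $\tau$. Also, for $i>0$ we do not compute the rational Betti numbers. The number of components does not depend on the coefficients.

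The double exponent in Basu's bound comes from triangulating the linear system. We use the duality in a different way. We first replace $S$ by the real part of a smooth complete intersection of quadrics $X=\{q=0\}$, with a quadratic Morse function $f$. By Smith theory, the real Betti numbers are determined by the Morse indices and by the intersection numbers of the complex vanishing cycles of $f$. These numbers can be read from the monodromy of a Picard--Fuchs equation. The usual way to find this equation is linear algebra on polynomials in $n$ variables, and it costs $2^{\Omega(n)}$. But the equation is also determined by the formal integrals
$$\int \phi(x)\,e^{-(f(x)+\omega q(x))/\hbar}\,dx\,d\omega,\qquad \omega q=\omega_1q_1+\cdots+\omega_kq_k,$$
which are \emph{Gaussian} in $x$. Integrating out the variables leaves an integral in $O(k)$ dimensions, twisted by the square root of a symmetric determinant of degree at most $n$. That integral can be expanded in time $n^{O(k)}$.

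Section 2 reviews earlier work. Section 3 expresses the Betti numbers through vanishing cycles. Section 4 contains the duality argument, and Section 5 derives the Picard--Fuchs equation from it. Section 6 shows that the monodromy can be computed quickly. Section 7 reduces the general case to the smooth one and proves Theorem \ref{main}. Section 8 treats sharpness and gives examples.

\section{Algorithms for intersections of real quadrics}

Barvinok \cite{Bar93} showed that feasibility of a fixed number of homogeneous quadratic equations is decidable in polynomial time. Grigoriev and Pasechnik \cite{GP} find a point in every component of a set defined by $k$ quadrics with complexity $n^{O(k)}$, without deciding which of these points lie in the same component. Basu \cite{BaEuler} computes the Euler characteristic with complexity $n^{O(k)}$. Roadmap algorithms do decide connectivity \cite{BPR,BaRo,SeS}, but they are exponential in $n$ even for fixed $k$.

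Several of our tools have a history. Smith theory is a classical tool for real varieties \cite{Kh}. The link between complex conjugation and intersections of vanishing cycles goes back to A'Campo and Gusein-Zade; see \cite{AGV,Va}. Sert\"oz \cite{Ser} and Lairez, Pichon-Pharabod and Vanhove \cite{LPV} integrate Picard--Fuchs equations numerically to obtain periods and homology of complex hypersurfaces. The relation between periods of intersections of quadrics and double covers branched along the determinant is classical; see for instance \cite{OG}. Explicit uniform bounds for Picard--Fuchs equations, doubly exponential in the degree, were obtained by Binyamini, Novikov and Yakovenko \cite{BNY}. Lemma \ref{points} below follows the method of \cite{Bar93,GP}, and Lemma \ref{basis} is a form of identity testing for powers of linear forms, in the spirit of \cite{Sax}.

We use freely that the following take polynomial time: linear algebra over $\Q$ and over explicitly given number fields, factorization and root approximation for univariate polynomials, and sign determination for real algebraic numbers.

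\section{The vanishing cycles approach}

Let $1\leq k<n$ and let $f,q_1,\ldots,q_k$ be real polynomials of degree at most two in $n$ variables. Denote by $g^h$ the homogenization of $g$ in degree two, and by $g^\infty$ its quadratic part. The critical points of
$$F(x,\omega)=f(x)+\omega q(x)$$
are the affine solutions of the following system on $\CP^n\times\CP^k$:
\begin{equation}\label{lagrange}
q_1^h=\cdots=q_k^h=0,\qquad \partial_{x_j}(\omega_0f^h+\omega q^h)=0\quad(1\leq j\leq n).
\end{equation}
Its bihomogeneous B\'ezout number is
$$\mu=2^k\binom nk .$$
We call $(f,q)$ \emph{regular} if (\ref{lagrange}) has exactly $\mu$ solutions, none of them satisfies $x_0\omega_0=0$, and $f$ takes distinct values at them. The solutions are then simple.

Until the end of Section 6 we assume that $(f,q)$ is regular, that its coefficients are integers of bit size at most $\tau$, and that $m=n-k$ is \emph{odd and at least three}. We put $N=n^k\tau$, and ``polynomial'' means $N^{O(1)}$. Note that $n\leq\mu\leq N^2$.

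Regularity implies that $X=\{q=0\}\subset\C^n$ is smooth of dimension $m$, and that $f|_X$ has $\mu$ critical points $x^{(j)}$, all nondegenerate. Set
$$t_j=f(x^{(j)}),\quad \Sigma=\{t_1,\ldots,t_\mu\},\quad \chi(t)=\prod_j(t-t_j),\quad X_t=X\cap\{f=t\}.$$
The absence of solutions with $x_0=0$ says:
\begin{equation}\label{infinity}
df^\infty,dq_1^\infty,\ldots,dq_k^\infty\textrm{ are independent at all nonzero zeros of }q^\infty .
\end{equation}
Thus all the projective closures $\overline X_t$ are smooth along the hyperplane at infinity and transversal to it. We can therefore apply Picard--Lefschetz theory \cite{Lam,AGV} to $f:X\to\C$, using trivializations of the family $\overline X_t$ that preserve this hyperplane. It gives the following facts.

The map $f$ is a fibration over $\C\setminus\Sigma$. Let $\Pi$ be a closed rectangle whose boundary misses $\Sigma$, and let $a\in\partial\Pi$. Then $H_*(f^{-1}(\Pi),X_a;\Z)$ is concentrated in degree $m$, and has a basis of thimbles, one for each point of $\Pi\cap\Sigma$. The monodromy around $t_j$ acts on $H_{m-1}(X_t)$ by the reflection
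\begin{equation}\label{PL}
T_j\gamma=\gamma-\varepsilon\av{\gamma,\delta_j}\delta_j,\qquad \av{\delta_j,\delta_j}=2\varepsilon,
\end{equation}
where $\delta_j$ is the vanishing cycle and the sign $\varepsilon$ depends only on $m$. Finally, $\overline X$ is a smooth complete intersection transversal to the hyperplane at infinity, so the Gysin sequence and the Lefschetz theorem give $H_{m-1}(X;\C)=0$. Hence $H_{m-1}(X_t;\C)$ is spanned by $\mu$ vanishing cycles.

Suppose that the real part $X_\R$ is compact. Number the real critical values as $t_1<\cdots<t_\nu$. The corresponding critical points are real, because critical values are distinct. Let $M_j$ be the sublevel set of $f|_{X_\R}$ at a level slightly above $t_j$. Choose $\beta>0$ such that all nonreal points of $\Sigma$ satisfy $|\mathrm{Im}\,t|>2\beta$, and transport $\delta_1,\ldots,\delta_\nu$ to a common fiber within the strip $0<\mathrm{Im}\,t<2\beta$. Let $U_j$ be the strictly upper triangular $j\times j$ matrix over $\Z_2$ with entries $\av{\delta_i,\delta_l}$, $i<l\leq j$.

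\begin{propo}\label{smith}
We have $b(M_j)=j-2\rk U_j$. Consequently $U_\nu$ and the Morse indices of $f|_{X_\R}$ determine all the numbers $b_i(X_\R)$.
\end{propo}

\begin{proof}
Take $\Pi=[a,c]\times[-\beta,\beta]$, with $a<t_1$ and $c$ slightly above $t_j$. Complex conjugation $\iota$ acts on the semialgebraic pair $(f^{-1}(\Pi),X_a)$ with fixed pair $(M_j,\emptyset)$. In high degrees the equivariant $\Z_2$-cohomology of a pair equals that of its fixed pair \cite[Ch.~VII]{Br}, so it has dimension $b(M_j)$. On the other hand the Borel spectral sequence has a single row, so this dimension is that of $\ker(1+\iota)/\mathrm{im}(1+\iota)$ on the $j$-dimensional space $H_m(f^{-1}(\Pi),X_a;\Z_2)$. Hence $b(M_j)=j-2\rk(1+\iota)$.

Let $\Delta_l$ be the thimble along a path from $a$ to $t_l$ above the real axis. Then $\iota\Delta_l$ is the thimble along the conjugate path. Push the first path across $t_1$, then across $t_2$, and so on up to $t_{l-1}$. When it crosses $t_i$, its part between $a$ and $t_i$ is already below the axis, and its part between $t_i$ and $t_l$ is still above. By the Picard--Lefschetz formula for thimbles, the class changes by $\av{\delta_i,\delta_l}\iota\Delta_i$. Therefore $\iota\Delta_l=\Delta_l+\sum_{i<l}\av{\delta_i,\delta_l}\iota\Delta_i$. Applying $\iota$, we see that $U_j$ is the matrix of $1+\iota$.

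For the last statement, let $M_0=\emptyset$ and let $i$ be the index of $x^{(j)}$. In passing from $M_{j-1}$ to $M_j$, either $b_i$ grows by one or $b_{i-1}$ drops by one, and nothing else changes. The sign of $b(M_j)-b(M_{j-1})$ tells which.
\end{proof}

\section{Integrating out the variables}

For $I\subset\{1,\ldots,n\}$ with $|I|\leq k$, let $z=(x_I,\omega)$ and let $v$ be the remaining coordinates of $x$. Since $F$ is quadratic in $x$, we can write $F=\frac12v^TB(z)v+b(z)^Tv+c(z)$ with $B$ symmetric. Away from the determinantal hypersurface $\{\det B=0\}$ we complete the square:
\begin{equation}\label{square}
F=\tfrac12w^TB(z)w+\Phi(z),\qquad w=v+B^{-1}b,\qquad \Phi=c-\tfrac12b^TB^{-1}b .
\end{equation}
The functions $\det B$ and $\Phi$, and the entries of $B^{-1}$ and $B^{-1}b$, are rational of degree $O(n)$ in at most $2k$ variables. Their numerators and denominators are determinants, so they can be found by interpolation in polynomial time.

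\begin{lemma}\label{points}
In polynomial time one can compute $\chi$ and, for each critical point of $F$, its coordinates as elements of $\Q(t_j)$ and a set $I$ as above with $\det B\neq0$ at that point.
\end{lemma}

\begin{proof}
At a critical point the Hessian of $F$ is invertible. So the kernel of its $xx$-block meets $\ker dq$ trivially, and has dimension at most $k$. A symmetric matrix has an invertible principal submatrix of size equal to its rank; hence a suitable $I$ exists.

For each of the $n^{O(k)}$ sets $I$, the critical points of $F$ with $\det B\neq0$ correspond by (\ref{square}) to the solutions of $d\Phi=0$, $\det B\neq0$. These form a finite semialgebraic set in at most $4k$ real variables, defined in degree $O(n)$. The sampling algorithm of \cite[Ch.~13]{BPR} finds a point in each component of a set defined by $s$ polynomials of degree $d$ in $l$ variables in time $(sd)^{O(l)}$ times a polynomial in the bit size. It therefore lists all our solutions in polynomial time, each in an explicit number field. Since the $t_j$ are distinct, Galois theory shows that the coordinates of the $j$-th point lie in $\Q(t_j)$. Linear algebra gives their expressions and the minimal polynomial of $t_j$.
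\end{proof}

For $E\subset\{1,\ldots,n\}$ with $|E|=k+1$, consider the vector field
$$\xi_E\psi=\det\frac{\partial(q_1,\ldots,q_k,\psi)}{\partial x_E}.$$
It has zero divergence, it annihilates every $q_a$, and its coefficients have degree at most $k$. These fields span the tangent spaces of $X$. Since $f|_X$ is Morse, $J=(q_a,\xi_Ef)\subset\Q[x]$ is the ideal of the $\mu$ points $x^{(j)}$. By Lemma \ref{points} we can compute in the algebra $\mathcal A=\Q[x]/J\simeq\Q[t]/(\chi)$. Let $\mathcal A_d$ be the image in $\mathcal A$ of the polynomials of degree at most $d$.

\begin{lemma}\label{division}
We have $\mathcal A_{nk}=\mathcal A$. Every $g\in J$ of degree at most $d$ can be written as $\sum_ag_aq_a+\sum_E\psi_E\,\xi_Ef$ with $\deg\psi_E\leq d-k-1$.
\end{lemma}

\begin{proof}
Homogenize the generators of $J$ in degrees $2$ and $k+1$, and let $J^h$ be the ideal they generate. By (\ref{infinity}) their restrictions to $x_0=0$ have no common nontrivial zero. By Macaulay's theorem these restrictions generate all forms of degree greater than $nk$, which proves the first claim.

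The ring $\Q[x_0,\ldots,x_n]/(q^h)$ is a complete intersection. In it, $J^h$ is the ideal of maximal minors of a $(k+1)\times n$ matrix, and has the expected codimension $n-k$. So the quotient by $J^h$ is Cohen--Macaulay \cite[Thm.~18.18]{Ei}, of dimension one. As $x_0$ vanishes at none of its $\mu$ points, $x_0$ is not a zero divisor. The homogenization of $g$ in degree $d$ belongs to $J^h$ after multiplication by a power of $x_0$, hence it belongs to $J^h$.
\end{proof}

The polynomials $\psi_E$ are too large to be computed, and we only use their existence. What we compute are Gaussian integrals of a basis of $\mathcal A$. These are hard to evaluate for monomials, where they are hafnians, but easy for powers of affine functions.

\begin{lemma}\label{basis}
In polynomial time one can find a basis $\phi_1=1,\phi_2,\ldots,\phi_\mu$ of $\mathcal A$ such that for every $d$ its elements of degree at most $d$ span $\mathcal A_d$, and each $\phi_l$ is a power $\ell^d$, $d\leq nk$, of an affine function with integer coefficients in $[0,nk]$.
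\end{lemma}

\begin{proof}
Given at most $n+1$ affine functions, we can find a basis of the span in $\mathcal A$ of their $d$-fold products by $d$ rounds of multiplying and discarding dependent products. In particular we can compute $\mathcal A_d$.

Suppose that the elements chosen so far span a space $V$ with $\mathcal A_{d-1}\subset V\subsetneq\mathcal A_d$. Find a linear functional $\Lambda$ vanishing on $V$ but not on $\mathcal A_d$. Then $\Lambda\big((u_0+u_1x_1+\cdots+u_nx_n)^d\big)$ is a nonzero polynomial of degree $d$ in $u$. So we can fix $u_0,u_1,\ldots$ in $\{0,\ldots,d\}$, one at a time, keeping it nonzero. This condition can be tested. If $\ell_0=u_0+\cdots+u_ix_i$ is the part already fixed, it says that $\Lambda$ does not vanish on the span of the $d$-fold products of $\ell_0,x_{i+1},\ldots,x_n$. We end with a power $\ell^d\notin V$, which we add to the basis.
\end{proof}

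Let $\mathcal R\subset\Q[x,\hbar]$ be the $\Q[\hbar]$-module spanned by the elements
\begin{equation}\label{relations}
\psi q_a,\qquad \psi\,\xi_Ef-\hbar\,\xi_E\psi\qquad(\psi\in\Q[x]).
\end{equation}
The following is the main step of the paper.

\begin{teo}\label{connection}
In polynomial time one can compute $A_{il}\in\Q[\hbar]$ such that
\begin{equation}\label{matrixA}
f\phi_i\equiv\sum_{l=1}^\mu A_{il}(\hbar)\phi_l\pmod{\mathcal R},\qquad 1\leq i\leq\mu .
\end{equation}
\end{teo}

\begin{proof}
By Lemmas \ref{division} and \ref{basis}, a polynomial of degree $d$ is congruent modulo $\mathcal R$ to a rational combination of the $\phi_l$ plus $\hbar\sum_E\xi_E\psi_E$. The last sum has degree at most $d-2$. By iteration, polynomials $A_{il}$ as in (\ref{matrixA}) exist, with degree less than $e=nk+2$.

Let $\av{g}_j\in\C[[\hbar]]$ be the formal stationary phase expansion of $\int ge^{-F/\hbar}dx\,d\omega$ at the $j$-th critical point of $F$, divided by the one for $g=1$. It is a $\C[[\hbar]]$-linear functional on formal power series at that point. We only need the normalization and integration by parts:
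\begin{equation}\label{parts}
\av{1}_j=1,\qquad \av{\xi F}_j=\hbar\av{\operatorname{div}\xi}_j\quad\textrm{for every formal vector field }\xi .
\end{equation}
The derivatives of $F$ generate the maximal ideal. So (\ref{parts}) shows that the constant term of $\av g_j$ is the value of $g$ at the point, and that $\av g_j=O(\hbar^e)$ if $g$ vanishes to order $2e$.

Taking $\xi=\psi\partial_{\omega_a}$ and $\xi=\psi\xi_E$, we see that $\av{\cdot}_j$ vanishes on $\mathcal R$. Therefore
$$\av{f\phi_i}_j=\sum_lA_{il}(\hbar)\av{\phi_l}_j\qquad\textrm{for all }i,j.$$
The matrix $\phi_l(x^{(j)})$ is invertible, so these equations modulo $\hbar^e$ determine the $A_{il}$. We will see that the coefficients of the $j$-th equations lie in $\Q(t_j)$, so they amount to a rational linear system of polynomial size. Now $f$ is a combination of $O(n^2)$ squares of affine functions, and $\ell_1^2\ell^d$ is a combination of the powers $(\ell+s\ell_1)^{d+2}$, $s=0,\ldots,d+2$. It is thus enough to compute $\av{\ell^d}_j$ modulo $\hbar^e$, for $\ell$ affine and $d\leq e$.

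Fix $j$, drop it from the notation, and use the coordinates $(w,z)$ of (\ref{square}), with $z$ translated so that the critical point is the origin. This change has Jacobian one, so it preserves divergences. Write $\ell=\alpha(z)+u^Tw$ with $u$ constant, and put $\kappa(z)=u^TB^{-1}u$. Let $g$ be a series in $z$. Applying (\ref{parts}) to $\xi=g\,(u^Tw)^{s-1}(B^{-1}u)\cdot\partial_w$ gives
$$\av{g\,(u^Tw)^s}=(s-1)\hbar\av{g\kappa\,(u^Tw)^{s-2}}.$$
Hence
\begin{equation}\label{gauss}
\av{\ell^d}=\sum_{0\leq 2s\leq d}\binom d{2s}(2s-1)!!\;\hbar^s\av{\kappa^s\alpha^{d-2s}} .
\end{equation}
The right hand side involves only functions of $z$. The case $s=2$ of the same rule gives, by polarization, $\av{g\,ww^T}=\hbar\av{gB^{-1}}$. So (\ref{parts}) for $\xi=g\,\partial_{z_i}$ becomes
\begin{equation}\label{dual}
\av{g\,\partial_i\Phi}=\hbar\big\langle\partial_ig-\tfrac12\,g\,\partial_i\log\det B\big\rangle .
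\end{equation}
This is integration by parts for the dual density $e^{-\Phi/\hbar}(\det B)^{-1/2}dz$.

Let $\mathcal J$ be the space of polynomials in $z$ over $\Q(t_j)$ of degree at most $2e$. Its dimension is at most $(2e+1)^{2k}=n^{O(k)}$. The critical point of $\Phi$ is nondegenerate. So for each monomial $g\in\mathcal J$ we can find, by linear algebra, $g_i\in\mathcal J$ with $g=g(0)+\sum_ig_i\partial_i\Phi$ up to terms of degree greater than $2e$. Let $Dg\in\mathcal J$ be the truncation of $\sum_i(\partial_ig_i-\frac12g_i\partial_i\log\det B)$, and extend $D$ linearly. By (\ref{dual}) we have $\av g\equiv g(0)+\hbar\av{Dg}$ modulo $\hbar^e$, and so
$$\av g\equiv\sum_{s<e}\hbar^s(D^sg)(0)\pmod{\hbar^e}.$$
The Taylor polynomials of the rational functions involved, the matrix of $D$ and its first $e$ powers are computable in polynomial time. Together with (\ref{gauss}) this finishes the proof.
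\end{proof}

\section{The Picard--Fuchs equation}

Let $\Omega=dx/(dq_1\wedge\cdots\wedge dq_k)$ be the Gelfand--Leray volume form of $X$. For a locally constant class $\gamma\in H_{m-1}(X_t;\C)$ set
$$I_\gamma(t)=\int_\gamma\frac{\Omega}{df},\qquad y_\gamma=\partial_t^nI_\gamma .$$
The functions $y_\gamma$ form a local system $\mathcal S$ on $\C\setminus\Sigma$, of rank $r\leq\mu$.

Let $P_j(\phi)$ be the integral of $\phi\,\Omega/df$ over $\delta_j$, for $t$ near $t_j$. By the Morse lemma it is a convergent series
\begin{equation}\label{local}
P_j(\phi)=c_j(t-t_j)^{m/2-1}\big(\phi(x^{(j)})+O(t-t_j)\big),\qquad c_j\neq0,
\end{equation}
where the last factor is holomorphic. As $m$ is odd, $P_j(\phi)$ lies in the space $\mathcal F_j=(t-t_j)^{1/2}\C((t-t_j))$, on which $\partial_t$ is invertible. In particular $y_{\delta_j}\neq0$.

\begin{lemma}\label{growth}
For $s\geq0$, the derivative $y_\gamma^{(s)}$ is $O(|t-t_j|^{-n-s})$ near $t_j$ and is bounded near infinity. Moreover $y_\gamma$ depends only on the image of $\gamma$ in $H_{m-1}(\overline X_t;\C)$.
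\end{lemma}

\begin{proof}
Near $t_j$ write $\gamma=\gamma'+c\,\delta_j$ with $\av{\gamma',\delta_j}=0$. The class $\gamma'$ can be represented outside a Milnor ball, where the family is trivial. So $I_{\gamma'}$ is holomorphic at $t_j$, and (\ref{local}) gives the first estimate.

Near infinity substitute $x=x'/\zeta$ with $\zeta=t^{-1/2}$. The fiber becomes $\{q^h(\zeta,x')=0,\ f^h(\zeta,x')=1\}$. By (\ref{infinity}), for $\zeta=0$ its closure is smooth and transversal to the hyperplane at infinity. So the family is topologically trivial near $\zeta=0$, and $I_\gamma$ is $t^{n/2-k-1}$ times a holomorphic function of $\zeta$. This gives the second estimate.

If $\gamma$ vanishes in $H_{m-1}(\overline X_t;\C)$, it is orthogonal to all vanishing cycles. Then $I_\gamma$ is entire, hence a polynomial of degree less than $n$, and $y_\gamma=0$.
\end{proof}

\begin{propo}\label{operator}
In polynomial time one can compute an operator $L\in\Z[t]\langle\partial_t\rangle$ of order $r$ whose local solutions are exactly the elements of $\mathcal S$.
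\end{propo}

\begin{proof}
Take a basis $y_1,\ldots,y_r$ of $\mathcal S$, and expand the Wronskian $W(y_1,\ldots,y_r,y)$ as an operator in $y$. By (\ref{PL}), and since $y_{\delta_j}\neq0$, its coefficients change sign around each $t_j$. By Lemma \ref{growth}, after multiplication by $\chi^{r(n+r)+1/2}$ they become polynomials of degree at most $3\mu^3$. No nonzero operator of smaller order annihilates $\mathcal S$. So it suffices to find a nonzero annihilator of least order among those of order at most $\mu$ and degree at most $3\mu^3$.

Let $\hbar$ act on $\bigoplus_j\mathcal F_j$ as $\partial_t^{-1}$, and extend $P=(P_1,\ldots,P_\mu)$ linearly over $\Q[\hbar]$. On $X$ we have $d\psi\wedge dx_{E^c}=\pm(\xi_E\psi)\Omega$, with a sign independent of $\psi$. The Gelfand--Leray formula $\partial_t\int\eta=\int d\eta/df$, for $\eta=\psi\,dx_{E^c}$, gives $\partial_tP(\psi\,\xi_Ef)=P(\xi_E\psi)$. Thus $P$ vanishes on $\mathcal R$. Clearly $tP(\phi)=P(f\phi)$. So (\ref{matrixA}) yields, for $s\in\Z$,
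\begin{equation}\label{action}
t\,\hbar^sP(\phi_i)=\hbar^s\sum_lA_{il}(\hbar)P(\phi_l)+s\,\hbar^{s+1}P(\phi_i).
\end{equation}

The $P(\phi_l)$ are linearly independent over $\C[\hbar,\hbar^{-1}]$. Indeed, we may assume that the coefficients of a relation are polynomials, not all zero at $\hbar=0$. The leading terms in (\ref{local}) then contradict the invertibility of the matrix $\phi_l(x^{(j)})$.

Vanishing cycles span $H_{m-1}(X_t;\C)$. By analytic continuation, an operator $\sum c_{ab}t^a\partial_t^b$ annihilates $\mathcal S$ if and only if $\sum c_{ab}t^a\hbar^{-b-n}P(1)=0$. We expand each $t^a\hbar^{-b-n}P(1)$ in the $P(\phi_l)$ by applying (\ref{action}) $a$ times. Degrees and bit sizes stay polynomial. For each candidate order, the condition is thus a rational linear system of polynomial size in the $c_{ab}$.
\end{proof}

\section{A numerical bound}

Write the monic form of $L$ as $\partial_t^r+a_1\partial_t^{r-1}+\cdots+a_r$. Let $\Sigma'$ be the union of $\Sigma$ and the zeros of the leading coefficient of $L$, and let $d(t)$ be the distance from $t$ to $\Sigma'$. The bit size of $L$ alone would allow its solutions to grow doubly exponentially in $N$, which would make numerical integration too slow. We exclude this by Hodge theory. In this section $K$ denotes positive quantities bounded by a fixed power of $\mu$, not always the same.

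\begin{propo}\label{coefficients}
For $t\notin\Sigma'$ and $1\leq s\leq r$ we have $|a_s(t)|\leq(K/d(t))^s$.
\end{propo}

We first recall the facts we need. Let $\varrho|dt|$ be the hyperbolic metric of $\C\setminus\Sigma$, so that $\Delta\log\varrho=\varrho^2$. By the Schwarz lemma and by \cite{Os},
\begin{equation}\label{hyperbolic}
\varrho\leq 2/\mathrm{dist}(t,\Sigma),\qquad |\nabla\log\varrho|\leq 2/\mathrm{dist}(t,\Sigma).
\end{equation}
The image $H$ of $H_{m-1}(X_t;\C)$ in $H_{m-1}(\overline X_t;\C)$ is the primitive homology. It is a polarized variation of Hodge structure of rank $h\leq\mu$. Its flat connection is $\nabla_0+\theta+\theta^*$, where $\nabla_0$ preserves the Hodge metric and $\theta$ is the Higgs field. The Chern connection is $\nabla_0-\theta+\theta^*$, with curvature $-2[\theta,\theta^*]$. The basic estimate (\cite{Sim}; with this constant, \cite[\S2]{SaSc}) says that a polarized variation of rank $h$ on the punctured unit disk satisfies
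$$\|\theta(\partial_z)\|\leq\frac12\binom{h+1}3^{1/2}\frac1{|z|\,\big|\log|z|\big|}.$$
Apply it at $z=1/2$, after pulling back by a universal covering that sends $1/2$ to a given point. We get $\|\theta(\partial_t)\|\leq K\varrho$. Passing to the $i$-th exterior power multiplies operator norms by at most $i$. Hence, for a nonzero flat section $v$ and a nonzero holomorphic section $\sigma$ of $\bigwedge^iH^\vee$,
\begin{equation}\label{hodge}
\big|\nabla\log\|v\|\big|\leq K\varrho,\qquad \Delta\log\|\sigma\|\geq-K\varrho^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{coefficients}]
By Lemma \ref{growth}, for $1\leq i\leq r$ the Wronskian
$$\sigma_i(\gamma_1\wedge\cdots\wedge\gamma_i)=W(y_{\gamma_1},\ldots,y_{\gamma_i})$$
defines a nonzero single-valued holomorphic section $\sigma_i$ of $\bigwedge^iH^\vee$. Fix $t_0\notin\Sigma'$, and use the coordinate $z=40(t-t_0)/d(t_0)$.

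\emph{Step 1: growth of $\sigma_i$.} By Lemma \ref{growth}, (\ref{hyperbolic}) and the first inequality in (\ref{hodge}), the norm $\|\sigma_i\|$ is $O(|t-t_j|^{-K})$ near $t_j$ and $O(|t|^K)$ near infinity. So for suitable $K_1,K_2\leq K$ the function
$$G=\log\|\sigma_i\|+K_1\log\varrho+K_2\log|\chi|$$
is subharmonic off $\Sigma$ and bounded above near $\Sigma$. It extends subharmonically to $\C$, and $G\leq K\log|t|+O(1)$ at infinity. The maximum of $G$ on $|z|\leq R$ is then a convex function of $\log R$ with slope at most $K$. Thus $\max_{|z|\leq17}G\leq\max_{|z|\leq1}G+K$.

Take a flat basis of $H$ on $|z|\leq17$ that is orthonormal at $t_0$. Let $|\sigma_i|$ be the largest modulus of a coordinate of $\sigma_i$ in the induced basis. On this disk $\log\varrho$, $\log|\chi|$ and the logarithms of the norms of flat sections vary by at most $K$, by (\ref{hyperbolic}) and (\ref{hodge}). Hence there is a point $z_i$ with $|z_i|\leq1$ such that
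\begin{equation}\label{doubling}
\max_{|z|\leq17}|\sigma_i|\leq e^K|\sigma_i(z_i)| .
\end{equation}

\emph{Step 2: choice of a basis of $\mathcal S$.} Put $W_i=W(y_{\gamma_1},\ldots,y_{\gamma_i})$. For fixed $z$, this is a polynomial of degree at most one in each of the $hr$ coordinates of $\gamma_1,\ldots,\gamma_r$. Its largest coefficient has modulus $|\sigma_i(z)|$. On the torus where all these coordinates have modulus one we therefore have $|W_i(z)|\leq2^{hr}|\sigma_i(z)|$. By Mahler's inequality, the mean of $\log|W_i(z)|$ on the torus is at least $\log|\sigma_i(z)|$. So at some point of the torus $\prod_i|W_i(z_i)|\geq\prod_i|\sigma_i(z_i)|$, and then $|W_i(z_i)|\geq2^{-hr^2}|\sigma_i(z_i)|$ for every $i$. Fix these $\gamma_1,\ldots,\gamma_r$. By (\ref{doubling}),
$$\max_{|z-z_i|\leq16}|W_i|\leq e^K|W_i(z_i)|,\qquad 1\leq i\leq r .$$

\emph{Step 3: factorization.} By Jensen's formula $W_i$ has at most $K$ zeros $\zeta$ in $|z-z_i|\leq8$. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Ti},
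$$\Big|\frac{W_i'}{W_i}-\sum_\zeta\frac1{z-\zeta}\Big|\leq K\qquad\textrm{for }|z-z_i|\leq4,$$
and in particular for $|z|\leq3$. Choose a circle $|z|=R\in[1,2]$ at distance at least $1/K$ from all these zeros. Put $W_0=1$ and $u_i=\partial_z\log(W_i/W_{i-1})$. Cauchy's estimates give $|u_i^{(l)}|\leq K^{l+1}$ on the circle, for $l\leq r$. The $y_{\gamma_i}$ form a basis of $\mathcal S$, so the monic form of $L$ in the coordinate $z$ has the Frobenius factorization
$$(\partial_z-u_r)\cdots(\partial_z-u_1).$$
The coefficient of $\partial_z^{r-s}$ is a sum of at most $r^{2s}$ products $\pm\prod u_i^{(l_i)}$ with $\sum(l_i+1)=s$. So it is bounded by $K^s$ on the circle. This coefficient is $(d(t_0)/40)^sa_s$, which is holomorphic on $|z|\leq2$. The maximum principle gives the claim at $z=0$.
\end{proof}

\begin{teo}\label{smooth}
If $(f,q)$ is regular, $m\geq3$ is odd and $X_\R$ is compact, then all the numbers $b_i(X_\R)$ can be computed in time $N^{O(1)}$.
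\end{teo}

\begin{proof}
The Morse index at a real critical point is the index of the $xx$-block of the Hessian of $F$ restricted to $\ker dq$. It can be computed from Lemma \ref{points}. By Proposition \ref{smith} it remains to find $\av{\delta_i,\delta_l}$ modulo $2$.

The set $\Sigma'$ is the zero set of an integer polynomial of polynomial degree and bit size. So its points have modulus at most $2^{N^{O(1)}}$, and we can choose a power of two $\beta\geq2^{-N^{O(1)}}$ such that they are more than $10\beta$ apart. For $j\leq\nu$ take a dyadic $\tilde t_j$ within $\beta/10$ of $t_j$. Consider the loop that starts at $\sqrt{-1}\beta$, follows the line $\mathrm{Im}\,t=\beta$, goes around the square of side $2\beta$ centered at $\tilde t_j$, and returns. It stays at distance at least $\beta/2$ from $\Sigma'$, and its monodromy on $\mathcal S$ is induced by $T_j$. By (\ref{PL}), and since $y_{\delta_i}\neq0$,
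$$\operatorname{tr}\big((T_i-1)(T_l-1)\,\big|\,\mathcal S\big)=\av{\delta_i,\delta_l}^2 .$$
This integer has the parity we want, and it does not depend on a basis of $\mathcal S$. It suffices to compute it with error less than $1/2$.

Along each loop $\int|dt|/d(t)\leq\sum_{\zeta\in\Sigma'}\int|dt|/|t-\zeta|=N^{O(1)}$. So we can cut the loop into polynomially many steps $[t,t']$, with endpoints of polynomial bit size and $|t'-t|\leq d(t)/4$. On the disk of radius $d(t)/2$ around $t$, Proposition \ref{coefficients} gives $|a_s|\leq C^s$ with $C=2K/d(t)$. In the unknowns $C^{-s}y^{(s)}$, $0\leq s<r$, the equation $Ly=0$ is a first order system whose matrix has norm at most $rC$. By Gronwall's inequality its transition matrix is bounded by $e^{rK}$ on the disk. The transition matrix for $(y,y',\ldots,y^{(r-1)})$ is then bounded by $2^{N^{O(1)}}$.

By Cauchy's estimates, the Taylor polynomial of order $p$ of this matrix approximates its value at $t'$ within $2^{N^{O(1)}-p}$. That polynomial is found exactly, in time $(Np)^{O(1)}$, by solving a triangular linear system. Each monodromy matrix is a product of polynomially many such matrices of norm $2^{N^{O(1)}}$. Hence a polynomial value of $p$ gives the traces with the required accuracy.
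\end{proof}

\section{Transversality arguments}

We now replace $S$ by a regular system with few equations and coefficients of controlled size. In the next two lemmas $1\leq k<n$ are arbitrary.

\begin{lemma}\label{discriminant}
There is an integer polynomial $\mathcal D$ in the coefficients of $(f,q)$, with $\deg\mathcal D$ and $\log\|\mathcal D\|_1$ at most $n^{O(k)}$, which is nonzero exactly on the regular systems.
\end{lemma}

\begin{proof}
Let $R(T)$ be the bihomogeneous resultant of (\ref{lagrange}) and the form $\omega_0(Tx_0^2-f^h)$. If (\ref{lagrange}) has infinitely many solutions, then $R=0$. Otherwise $R$ is a nonzero constant times the product of the values of this form at the $\mu$ solutions, counted with multiplicity. So $(f,q)$ is regular if and only if $R$ has degree $\mu$ and simple roots. Let $\mathcal D$ be the Sylvester determinant of $R$ and $R'$, taken with degrees $\mu$ and $\mu-1$.

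The degree $d_i$ of the resultant in its $i$-th equation is the B\'ezout number of the other equations, which is $n^{O(k)}$. By \cite[Thm.~1.1]{So} its coefficients are bounded by $\prod_i s_i^{d_i}$, where $s_i$ is the number of monomials of the $i$-th equation. The bounds for $\mathcal D$ follow.
\end{proof}

With the conventions $x_0=1$ and $0^0=1$, consider the system
$$q_a^0=\sum_{j=0}^nj^{a-1}x_j^2\quad(1\leq a\leq k),\qquad f_{\lambda,\zeta}=\sum_{j=1}^nj^kx_j^2+\lambda\sum_{j=1}^n\zeta^jx_j .$$

\begin{lemma}\label{diagonal}
The system $(f_{\lambda,\zeta},q^0)$ is regular for some real $\lambda,\zeta$.
\end{lemma}

\begin{proof}
For $\lambda=0$ the last equations in (\ref{lagrange}) read $x_j(\omega_0j^k+\sum_a\omega_aj^{a-1})=0$. So at most $k$ of $x_1,\ldots,x_n$ are nonzero. By Vandermonde, the first equations force at least $k+1$ of $x_0,\ldots,x_n$ to be nonzero. Thus $x_0\neq0$, exactly $k$ other coordinates are nonzero, and $\omega_0\neq0$. Each choice of these coordinates gives $2^k$ solutions. We get $\mu$ solutions, all affine, and simple by B\'ezout's theorem. Choose $\zeta$ such that $\sum\zeta^jx_j$ separates them. Then the critical values have distinct derivatives in $\lambda$ at $0$, so they are distinct for small $\lambda\neq0$.
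\end{proof}

\begin{propo}\label{reduction}
Given $S$ as in Theorem \ref{main}, one can compute in time $(n+k)^{O(k)}\tau^{O(1)}$ a regular integer system with $k'=k+1$ equations in $n'=O(nk)$ variables, such that $n'-k'\geq3$ is odd, $X_\R$ is compact, and $b_i(X_\R)=b_i(S)$ for $i\leq n$.
\end{propo}

\begin{proof}
Introduce vectors of variables $y_0,\ldots,y_k$, each of dimension $n+2$ or $n+3$, so that $n'-k'$ is odd, where $n'$ counts all the variables $(x,y)$. Let $(f_{\lambda,\zeta},q^0)$ be the system of Lemma \ref{diagonal} for $n'$ and $k'$. Put $p_0=1-\rho|x|^2$ and, for $0\leq a\leq k$,
$$s_a=\sum_{j=0}^n(j+1)^ax_j^2>0,\qquad e_a=|y_a|^2-p_a-\eps s_a+\eta\,q^0_{a+1}.$$
The system $(f_{\lambda,\zeta},e)$ depends on five parameters $u=(\rho,\eps,\eta,\lambda,\zeta)$. Let $\mathcal D(u)$ be the value of $\mathcal D$ on it. Regularity is an open condition, and it is invariant under rescaling the equations. Letting $\eta\to\infty$, Lemma \ref{diagonal} shows that the polynomial $\mathcal D(u)$ is not zero. For an integer $M$ define the connected region
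$$\mathcal U=\{0<u_1\leq2^{-M},\quad 0<u_{i+1}\leq u_i^M\ \ (1\leq i\leq4)\}.$$
We can choose $M=(n+k)^{O(k)}\tau$, depending only on $n,k,\tau$, with the following two properties.

First, $\mathcal D(u)\neq0$ on $\mathcal U$. By Lemma \ref{discriminant} we may take $M$ larger than the degree of $\mathcal D(u)$ and $2^M$ larger than its $\ell^1$-norm. Consider its lexicographically smallest monomial, comparing the exponents of $u_5$ first. On $\mathcal U$ every other monomial is at most $2^{-M}$ times this one, so it cannot be cancelled.

Second, the quadratic part of $\rho^{-2}e_0+e_1+\cdots+e_k$ is positive definite on $\mathcal U$, and remains so when $\eta$ is lowered to zero. Indeed, for $\eps=\eta=0$ it is at least $|x|^2+|y|^2$, thanks to the term $\rho^{-1}|x|^2$. The other terms have coefficients at most $\rho^{M-2}(n+k)^{O(k)}$.

By these properties and Ehresmann's theorem, the real sets $\{e=0\}$ are compact manifolds, all diffeomorphic for $u\in\mathcal U$. The algorithm outputs the system at $u_i=2^{-M^i}$, with denominators cleared. To find its Betti numbers we are free to take $\rho$, then $\eps$, then $\eta$ as small as we like.

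Let $S_{\rho,\eps}=\{p_a+\eps s_a\geq0,\ 0\leq a\leq k\}$. By semialgebraic triviality \cite[Ch.~5]{BPR}, $S$ is homotopy equivalent to $S_{\rho,0}$ for small $\rho$, and $S_{\rho,0}$ is homotopy equivalent to $S_{\rho,\eps}$ for small $\eps$. Let $Z$ be the real set $\{e=0\}$ for $\eta=0$. It is compact and projects onto $S_{\rho,\eps}$. The fibers are products of points and spheres of dimension at least $n+1$. By the Vietoris--Begle theorem, $b_i(Z)=b_i(S)$ for $i\leq n$.

It remains to check that the $de_a$ are independent along $Z$ for all but finitely many $\eps$; then $Z$ is diffeomorphic to $\{e=0\}$ for small $\eta$. Suppose that $\sum_{a\in A}\omega_ade_a=0$ at a point of $Z$, with $A$ nonempty and all $\omega_a\neq0$. Then $y_a=0$ for $a\in A$. So the forms $p_a^h+\eps s_a^h$, $a\in A$, have a common zero in $\CP^n$ at which their differentials are dependent. The values $\eps\in\CP^1$ with this property form an algebraic set, and it suffices to exclude $\eps=\infty$. There a dependence reads $x_j\sum_{a\in A}\omega_a(j+1)^a=0$ for $0\leq j\leq n$. By Descartes' rule, fewer than $|A|$ of the $x_j$ are nonzero. Generalized Vandermonde matrices with distinct positive nodes are invertible, so the equations $s^h_a=0$ force $x=0$, a contradiction.
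\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{smooth} to the system given by Proposition \ref{reduction}. For that system $N=(n+k)^{O(k)}\tau^{O(1)}$. The Betti numbers of $S$ vanish in degrees above $n$.
\end{proof}

\begin{remark}
For $n\geq2$ and $k\leq n^2$ the running time is $n^{O(k)}\tau^{O(1)}$. For $k>n^2$ the roadmap algorithm of \cite[Ch.~16]{BPR} counts components in time $k^{n+1}2^{O(n^2)}\tau^{O(1)}\leq2^{O(k)}\tau^{O(1)}$. So $b_0(S)$ can be computed in time $n^{O(k)}\tau^{O(1)}$ for all $k$.
\end{remark}

\section{Sharpness and examples}

The next statement uses the standard splitting of Subset Sum into groups; compare \cite{PW}.

\begin{propo}
Under the Exponential Time Hypothesis, no algorithm decides whether $S$ is empty in time $C(k)\,n^{o(k)}\tau^{O(1)}$, whatever the function $C$.
\end{propo}

\begin{proof}
By the sparsification lemma \cite{IPZ} and the usual reduction from 3-SAT, the hypothesis gives $c>0$ such that Subset Sum with $\nu$ integers of $O(\nu)$ bits cannot be solved in time $O(2^{c\nu})$. Split the integers into $g$ nearly equal groups, and let $c_{a1},c_{a2},\ldots$ be the subset sums of the $a$-th group. Impose, for $1\leq a\leq g$,
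$$\sum_jx_{aj}^2=1,\qquad\sum_jc_{aj}x_{aj}^2=z_a,\qquad\sum_jc_{aj}^2x_{aj}^2=z_a^2 .$$
These equations imply $\sum_j(c_{aj}-z_a)^2x_{aj}^2=0$, so they are solvable exactly when $z_a$ is one of the $c_{aj}$. Finally, require that $\sum_az_a$ equals the target. We get $6g+2$ inequalities in $O(g2^{\nu/g})$ variables. For a large fixed $g$, the supposed algorithm would solve the instance in time $O(2^{c\nu})$.
\end{proof}

\begin{example}[Strict inequalities]
The condition $p(x)>0$ holds if and only if there are $u,v$ with $u=p(x)$, $uv=1$ and $u\geq0$. These $u,v$ are continuous functions of $x$. So the realization of any sign condition on $k$ quadratic polynomials is homeomorphic to a set defined by $O(k)$ weak quadratic inequalities in $n+O(k)$ variables, and Theorem \ref{main} applies to it.
\end{example}

\begin{example}[Unions]\label{unions}
The graph of $w=\max(u,v)$ is defined by $w\geq u$, $w\geq v$ and $(w-u)(w-v)=0$, and similarly for the minimum. Adding one variable for each atom and each connective, we see that Theorem \ref{main} holds for any formula built with $\wedge$ and $\vee$ from $k$ occurrences of weak quadratic inequalities.
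\end{example}

\begin{example}[Connectivity queries]
Let $a\neq a'$ be rational points of $S$ of bit size at most $\tau$. The arc
$$\Gamma=\big\{\big((1-s)a+sa',\,s(1-s)\big)\,\big|\,0\leq s\leq1\big\}\subset\R^{n+1}$$
is defined by a bounded number of quadratic conditions, because a line is the zero set of its squared distance function. The points $a$ and $a'$ lie in the same component of $S$ if and only if $b_0\big((S\times\{0\})\cup\Gamma\big)=b_0(S)$. By Example \ref{unions}, this can be decided in time $(n+k)^{O(k)}\tau^{O(1)}$.
\end{example}

\end{document}
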